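# Embedded minimal surfaces of genus $g$ with $g+2$ ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g$ we construct a properly embedded minimal surface in $\mathbb R^3$ with finite total curvature, genus $g$ and $g+2$ ends. This is the largest number of ends allowed by the Hoffman–Meeks conjecture. We also construct examples with $g+1$ ends for every $g\ge2$.

## 1. Introduction

Hoffman and Meeks conjectured that an orientable surface of genus $g$ with $r>2$ ends can be properly minimally embedded in $\mathbb R^3$ if and only if $r\le g+2$; see [MPR, Conjecture 1.1]. Meeks, Pérez and Ros [MPR] proved that $r$ is bounded in terms of $g$. The following existence results are known.

- Costa [C] and Hoffman–Meeks [HM] settled the case $r=3$. Wohlgemuth [W] constructed examples with four ends.
- Kapouleas [K] and Traizet [T] constructed embedded examples with arbitrarily many ends by gluing. Their many-ended examples have genus far above $r-2$.
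- Weber and Wolf [WW] constructed complete *immersed* minimal surfaces of every *odd* genus $g$ with $g+2$ ends, and versions with more handles. These are embedded outside a compact set. They conjectured that the surfaces are embedded, and noted that even genus requires a different treatment. The lack of an embeddedness proof is recorded again in [MPR, §1].

To my knowledge, embedded examples with $r\ge g+1$ were known only for a few small values of $g$.

**Theorem.** There is a connected, complete, properly embedded minimal surface in $\mathbb R^3$ of finite total curvature, with genus $g$, two catenoidal ends and $r-2$ planar ends, in each of the following cases:

**(a)** $r\ge3$ and $g=(k-1)(r-2)$, for any integer $k\ge2$;

**(b)** $r\ge4$ and $g=r-1$.

Taking $k=2$ in (a) gives $r=g+2$ for every $g\ge1$. Part (b), together with (a) for $k=r=3$, gives $r=g+1$ for every $g\ge2$. So the conjectured bound is attained in every genus, and the existence half of the conjecture holds whenever $r>g$. I do not address the remaining pairs with $r\le g$, or the upper bound itself. The proof does not use the existence results above.

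**Method.** The scheme is the one Huff [H] uses for soap films spanning tetrahedra; a related scheme appears in [WW]. One cuts the surface along symmetry planes to get a disc. The constant contact angles determine the circles bounding its Gauss image. The remaining moduli are fixed using a conformal invariant whose degenerations can be controlled. Finally, the disc is shown to be a graph.

Two changes make this work with arbitrarily many moduli.

1. Huff's invariant is extremal length, the reciprocal energy of a mixed boundary value problem. We use the renormalized energy of a mixed problem with poles, and optimize it over all moduli at once.
2. Our disc is not a graph over a plane. The bounds on its Gauss image show instead that it is a graph in the direction of *rotation* about the axis.

Optimizing over conformal structures, with holomorphic test maps, is inspired by eigenvalue optimization [YY, FS, KKMS]. Section 4 uses the classical principle that a small Gauss image forces stability [BC].

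## 2. A conformal invariant

Fix $k\ge2$ and put $\delta=1/k$ and $\alpha=\pi/k$. Let $W=\{0\le\arg z\le\alpha\}\subset\mathbb C$ be the closed wedge. For $\ell=0,1$, let $\sigma_\ell$ be the reflection in the line $L_\ell=e^{i\ell\alpha}\mathbb R$. These generate a dihedral group $\Gamma$ of order $2k$. Let $\sigma$ be the reflection in the bisector of $W$. We write $z\cdot z'=\operatorname{Re}(z\bar z')$.

### Configurations

Let $S=\{w=h+iv:0<v<\pi\}$. Let $\bar S$ be the closed disc obtained by adding both edges and the points $\pm\infty$. A *configuration* is a list of real numbers
$$c=(a_1<\dots<a_p;\ b_1<\dots<b_q),\qquad p\ge0,\quad q\ge1,\quad p\equiv q \pmod 2 .$$
Its *marked points* are the *axis points* $a_i$, the *middle ends* $b_j+i\pi$, and the two further *ends* $\pm\infty$. They cut $\partial\bar S$ into $p+q+2$ open arcs. Label the arcs alternately $0$ and $1$, giving label $0$ to the lower arc adjacent to $+\infty$.

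Let $\Sigma$ be the quotient of $\Gamma\times\bar S$ by $(\tau,w)\sim(\tau\sigma_\ell,w)$ for $w$ in the closure of an arc of label $\ell$. This is a closed connected Riemann surface, on which $\Gamma$ acts with fundamental domain $\bar S$. Euler's formula gives
$$\operatorname{genus}\Sigma=(k-1)(p+q)/2. \tag{1}$$

At a finite marked point $w_0$ put $\zeta=w-w_0$. At $\pm\infty$ put $\zeta=e^{\mp w}$. There is a conformal or anticonformal coordinate $t=\rho e^{i\psi}$ on $\Sigma$, with $t^k\in\{\pm\zeta,\pm\bar\zeta\}$, in which $S$ is the sector $0<\psi<\alpha$ and the arc of label $\ell$ is $\psi=\ell\alpha$. In this coordinate $\Gamma$ acts in the standard way.

The function $h$ extends to a $\Gamma$-invariant harmonic function on $\Sigma\setminus\{\pm\infty\}$. Near $\pm\infty$ it equals $\mp k\log|t|$.

### Harmonic maps

Assign a real *weight* $\lambda_e$ to each of the $q+2$ ends, and weight zero to the axis points. There is a unique $\Gamma$-equivariant harmonic map
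$$F_\lambda:\Sigma\setminus\{\text{ends}\}\to\mathbb C$$
such that $F_\lambda-\lambda_e/\bar t$ is bounded at each end $e$. Indeed, harmonic functions with prescribed poles exist on $\Sigma$ and are unique up to constants, and we may average over $\Gamma$.

On an arc of label $\ell$, the map $F=F_\lambda$ satisfies $F\in L_\ell$ and $F_v\perp L_\ell$. At a marked point, equivariance makes $F$ a series in $t^{1+jk}$ and $\bar t^{\,jk-1}$, $j\ge0$, with real coefficients:
$$F=\lambda_e/\bar t+m_e\,t+d_e\,\bar t^{\,k-1}+O(|t|^{k+1}). \tag{2}$$
The angular modes $e^{i(1+jk)\psi}$, $j\in\mathbb Z$, are orthogonal on $[0,\alpha]$ for the real inner product. Define the quadratic form
$$Q(\lambda)=Q_c(\lambda)=2\alpha\sum_e\lambda_em_e .$$

Call $U$ *admissible with weights $\lambda$* if $U=F_\lambda+G$ with $G\in H^1(\Sigma,\mathbb C)$ equivariant. Equivalently, $U$ is a map on $S$ with boundary values in $L_\ell$ on arcs of label $\ell$, which has finite Dirichlet energy after $\lambda_e/\bar t$ is subtracted near each end.

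Let $S_\varepsilon$ be $S$ with the sets $|t|\le\varepsilon$ at the ends removed. Put
$$\mathcal E(U)=\lim_{\varepsilon\to0}\Big[\int_{S_\varepsilon}|\nabla U|^2-\sum_e\int_0^\alpha|U(\varepsilon e^{i\psi})|^2\,d\psi\Big].$$

**Lemma 1.** We have
$$\mathcal E(F_\lambda+G)=-Q(\lambda)+\int_S|\nabla G|^2,\qquad \frac{\partial Q}{\partial\lambda_e}=4\alpha m_e .$$

*Proof.* The arcs contribute nothing to Green's formula. So the bracket equals
$$\int_{S_\varepsilon}|\nabla G|^2-\sum_e\int_0^\alpha\big[(\varepsilon F_\rho+F)\cdot(F+2G)+|G|^2\big]\,d\psi .$$
Since $G$ has mean zero on the full circle $|t|=\varepsilon$, we have $\int|G|^2d\psi\le\int_{|t|<\varepsilon}|\nabla G|^2\to0$. By (2), $\varepsilon F_\rho+F=O(\varepsilon)$, and by orthogonality $\int(\varepsilon F_\rho+F)\cdot F\,d\psi\to2\alpha\lambda_em_e$. This proves the first formula.

Green's second identity for $F_\lambda$ and $F_{\lambda'}$ gives $\sum\lambda_em'_e=\sum\lambda'_em_e$, which proves the second. ∎

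**Lemma 2.** Suppose all $\lambda_e\ge0$ and $\lambda\ne0$. Then:

1. $F(S)\subset\operatorname{int}W$.
2. On an arc of label $\ell$, $F\neq0$, and the inward normal derivative of $F$ points strictly to the side of $L_\ell$ containing $W$.
3. $m_e>0$ at every marked point of weight zero.

*Proof.* Near an end of positive weight, (2) shows that $\arg F$ increases from $0$ to $\alpha$ as $\psi$ does. So $F\in W$ there.

Let $\Pi$ be the nearest-point projection onto $W$. It is $1$-Lipschitz and maps each $L_\ell$ into itself. Hence $\Pi\circ F|_S$ is admissible with the same weights and no larger $\mathcal E$. By Lemma 1 it equals $F$, so $F(S)\subset W$.

The strong maximum principle and Hopf's lemma, applied to the components of $F$ normal to $L_0$ and $L_1$, give statement 1 and the claim about the normal derivative. The harmonic function $F\cdot e^{i\ell\alpha}$ is positive in $S$ and even across an arc of label $\ell$. It is therefore positive on that arc, so $F\ne0$ there.

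Finally, if $\lambda_e=0$, then
$$\alpha\rho\, m_e=\int_0^\alpha F(\rho e^{i\psi})\cdot e^{i\psi}d\psi>0,$$
because $\alpha\le\pi/2$. ∎

By statement 3, all off-diagonal entries of $Q$ are positive. In particular $Q(|\lambda|)\ge Q(\lambda)$, where $|\lambda|$ is taken entrywise. Our invariant is
$$\mu(c)=\sup\{Q_c(\lambda):\lambda_{-\infty}=\lambda_{+\infty}=1\}\in(-\infty,\infty].$$
Let $Q^0$ be the restriction of $Q$ to $\{\lambda_{\pm\infty}=0\}$.

**Lemma 3.** We have $\mu(c)<\infty$ if and only if $Q^0$ is negative definite. In that case the supremum is attained at a unique $\lambda$. All its entries are positive, and $m_e=0$ at every middle end.

*Proof.* Suppose $Q^0(\xi)\ge0$ with $\xi\ne0$. Then $Q^0(|\xi|)\ge0$, and positivity of the off-diagonal entries gives $Q\big((1,0,\dots,0,1)+s|\xi|\big)\to\infty$ as $s\to\infty$.

If $Q^0$ is negative definite, there is a unique maximizer $\lambda$. It satisfies $m_e=0$ at the middle ends by Lemma 1. Uniqueness gives $\lambda=|\lambda|$, and Lemma 2(3) excludes zero entries. ∎

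The Hopf differential of $F=F_\lambda$ is $H\,dw^2$, where
$$H=4F_w(\bar F)_w=|F_h|^2-|F_v|^2-2i\,F_h\cdot F_v .$$
The function $H$ is holomorphic in $S$ and real on the arcs. By (2), it extends meromorphically in $\zeta$ to each marked point, with
$$H=-4\delta^2\lambda_em_e\,\zeta^{-2}+O(|\zeta|^{-1})\ \text{ at finite marked points},\qquad H\to-4\delta^2\lambda_em_e\ \text{ at }\pm\infty. \tag{3}$$

**Lemma 4.** The form $Q_c$ depends smoothly on $c$. The derivative of $Q_c(\lambda)$ with respect to the position of a finite marked point $w_0$ is $-\pi\operatorname{Res}_{w_0}H$.

*Proof.* Move the marked points by $\Psi_s(w)=w+\sum s_i\chi_i(w)$. Here $\chi_i$ is a real radial cutoff with small support, equal to $1$ near the $i$-th finite marked point. The map $U\mapsto U\circ\Psi_s^{-1}$ is a bijection of admissible maps that preserves weights, and
$$\mathcal E_{c+s}(U\circ\Psi_s^{-1})=\mathcal E_c(U)+B_s(U).$$
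The term $B_s$ is the integral of a quadratic form in $\nabla U$ over a compact set containing no marked point. Its coefficients are smooth in $s$ and vanish at $s=0$. By Lemma 1,
$$Q_c(\lambda)-Q_{c+s}(\lambda)=\min_G\Big[\int_S|\nabla G|^2+B_s(F_\lambda+G)\Big].$$
This is a smooth family of coercive quadratic problems on a fixed Hilbert space. So the minimum is smooth in $s$. Its $s_i$-derivative at $0$ is
$$\partial_{s_i}B_s(F_\lambda)\big|_{s=0}=-2\operatorname{Re}\int_S H\,\partial_{\bar w}\chi_i=\pi\operatorname{Res}H,$$
where the last step uses reflection and Stokes' theorem. ∎

We also need to allow axis points to collide.

**Lemma 5.** Let $c^\nu$ be configurations with fixed $p,q$ whose entries converge, and suppose the limits of the $b_j$ are distinct. Let $c'$ consist of these limits, together with those points that are limits of an odd number of the $a_i$. Then $Q_{c^\nu}\to Q_{c'}$. Moreover $F^\nu_\lambda\to F'_\lambda$ smoothly on compact subsets of $\bar S$ that avoid the limits of the marked points. In particular
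$$\mu(c')\le\liminf\mu(c^\nu).$$

*Proof.* Write $F_\lambda^\nu=K^\nu+G^\nu$, where $K^\nu=\sum_e\chi(|t|)\lambda_e/\bar t$ for a fixed cutoff $\chi$ of small support. Poincaré's inequality on the discs about the ends gives
$$\int|\nabla G^\nu|^2=\int G^\nu\cdot\Delta K^\nu\le C\|\nabla G^\nu\|_{L^2}.$$
So $G^\nu$ has bounded energy and is bounded in $L^2$ on those discs. By interior estimates and reflection, a subsequence of $F^\nu_\lambda$ converges in the stated sense.

The limit is harmonic and obeys the reflection conditions of $c'$. It has finite energy once its poles are subtracted. Isolated singularities of finite energy are removable, so the limit is $F'_\lambda$. The numbers $m_e$ are determined by Fourier coefficients on fixed circles, so they converge too. ∎

## 3. Critical points give minimal surfaces

By Lemmas 3 and 4, the set $\{\mu<\infty\}$ is open and $\mu$ is smooth on it.

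**Proposition 6.** Let $c$ be a critical point of $\mu$ with $0<\mu(c)<\infty$, and let $\lambda$ be the maximizing weights. Then for some $\kappa>0$, the map $X=(F_\lambda/\kappa,\ h)$ is a proper conformal minimal immersion of $\Sigma\setminus\{\text{ends}\}$ into $\mathbb C\times\mathbb R$. It has finite total curvature, two catenoidal ends and $q$ planar ends.

*Proof.* At each finite marked point $\lambda_em_e=0$, so by (3) the pole of $H$ is at most simple. Since $\lambda$ is the maximizer, the derivatives of $\mu$ equal those of $Q_c(\lambda)$ with $\lambda$ fixed. By Lemma 4 all residues vanish.

Thus $H$ is bounded on $S$ and real on the boundary, so it is a real constant. By (3),
$$H=-4\delta^2m_{+\infty}=-4\delta^2m_{-\infty}.$$
Since $2\alpha(m_{+\infty}+m_{-\infty})=\mu(c)>0$, we have $H=-\kappa^2$ with $\kappa>0$. This says exactly that the harmonic map $X$ is conformal.

Away from the marked points $dh\neq0$. At the axis points $dF\ne0$, by Lemma 2(3). So $X$ is an immersion.

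All ends have positive weight. Hence (2) and the local form of $h$ show that $X$ is proper, and therefore complete, with catenoidal ends at $\pm\infty$ and planar middle ends. The total curvature is finite because $\partial X$ is meromorphic on $\Sigma$. ∎

## 4. Embeddedness

The next proposition holds for all $p$ and $q$. It does not depend on how the immersion was found.

**Proposition 7.** Let $F=F_\lambda$ have positive weights at all ends, and suppose that $X=(F,h)$ is conformal. Then $X$ is injective.

*Proof.* **Step 1: the Gauss image.** Conformality means $H=-1$. By (3), $m_e=0$ at the middle ends. On $S$ we can write
$$F_v=\cosh u\;e^{i\theta},\qquad F_h=-i\sinh u\;e^{i\theta}.$$
Then $2iF_w=e^{u+i\theta}$ and $-2iF_{\bar w}=e^{-u+i\theta}$. So $u+i\theta$ is holomorphic. The unit normal is
$$N=\frac{(ie^{i\theta},\ \sinh u)}{\cosh u}.$$

We have $m_e>0$ at the axis points and $\lambda_e>0$ at the ends. By (2), $e^{u+i\theta}$ is therefore a nonvanishing holomorphic function of $\zeta$ times
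$$\zeta^{\pm(1-\delta)},\qquad \zeta^{\pm(1+\delta)},\qquad \zeta^{\pm\delta}$$
at an axis point, a middle end and an infinite end, respectively. So $\theta$ is bounded. Its boundary values jump by $\pm(\pi-\alpha)$, $\pm(\pi+\alpha)$ and $\pm\alpha$ at these points.

By Lemma 2(2), the boundary values of $\theta$ modulo $2\pi$ are as follows.

| | label 0 | label 1 |
|---|---|---|
| lower edge | $\pi/2$ | $\alpha-\pi/2$ |
| upper edge | $-\pi/2$ | $\alpha+\pi/2$ |

No jump is a multiple of $\pi$, so these congruences determine the sign of every jump. Choose the branch with $\theta=\pi/2$ on the last lower arc. Following the boundary, we see that the table gives the exact values of $\theta$. By the maximum principle,
$$-\pi/2<\theta<\alpha+\pi/2\quad\text{in }S. \tag{4}$$

**Step 2: boundary behaviour of $P$.** Put
$$P=F\cdot e^{i\theta}=\frac{\partial_v|F|^2}{2\cosh u}.$$
On the arcs $P=0$, since $F\perp F_v$ there. We claim that $\liminf P\ge0$ at each marked point.

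At an axis point, $F\to0$.

At $\pm\infty$, $|t|$ depends only on $h$. So (2) gives $\partial_v|F|^2=O(1)$, while $\cosh u\to\infty$.

At a middle end, $m_e=0$ gives
$$|F|^2=\lambda_e^2|\zeta|^{-2\delta}+O(|\zeta|^{1-2\delta}),$$
and the error term has gradient $O(|\zeta|^{-2\delta})$. The leading term increases with $v$. Since $\cosh u$ is comparable to $|\zeta|^{-1-\delta}$, we get $P\ge-C|\zeta|^{1-\delta}$. This proves the claim.

**Step 3: $P>0$ in $S$.** The functions
$$J=\frac{P}{\cosh u},\qquad n_\beta=\frac{\cos(\theta-\beta)}{\cosh u}$$
are the normal components of the rotation field $(iF,0)$ and the translation field $(ie^{i\beta},0)$. So both solve the Jacobi equation
$$\Delta f+\frac{2|\nabla\theta|^2}{\cosh^2u}\,f=0 .$$

By Lemma 2(1), $0<\arg F<\alpha\le\pi/2$. Hence $P>0$ wherever $0\le\theta\le\alpha$.

Suppose $\Omega$ is a component of $\{P<0\}$. By (4), $\theta(\Omega)$ lies in $(-\pi/2,0)$ or in $(\alpha,\alpha+\pi/2)$. Let $\beta$ be the midpoint of that interval, so that $\cos(\theta-\beta)\ge1/\sqrt2$ on $\Omega$. The quotient
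$$f=J/n_\beta=P/\cos(\theta-\beta)$$
satisfies $\operatorname{div}(n_\beta^2\nabla f)=0$ and is negative in $\Omega$. By Step 2, it tends to $0$ at every boundary point of $\Omega$ in the compact disc $\bar S$. This contradicts the maximum principle.

So $J\ge0$, and the Jacobi equation shows that $J$ is superharmonic. It is not identically zero, because $|F|\to\infty$ along the segment $h=b_1$. Hence $J>0$ and $P>0$ in $S$.

**Step 4: injectivity.** By Step 3, $|F|$ is strictly increasing on each segment $h=\text{const}$. So the $\Gamma$-invariant pair $(|F|,h)$ separates the points of $\bar S\setminus\{\text{ends}\}$.

Suppose $X(\tau w)=X(\tau'w')$ with $\tau,\tau'\in\Gamma$ and $w,w'\in\bar S\setminus\{\text{ends}\}$. Then $w=w'$, and $\tau^{-1}\tau'$ fixes $F(w)$. By Lemma 2, $w$ and $F(w)$ have the same stabilizer in $\Gamma$. It is trivial for $w\in S$, it is $\{1,\sigma_\ell\}$ on an arc of label $\ell$, and it is $\Gamma$ at an axis point. Hence $\tau w=\tau'w'$. ∎

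It remains to find critical points of $\mu$ with positive value.

## 5. Lower bounds by folding

For a holomorphic function $\varphi$, define the folded map
$$T_\varphi=(\operatorname{Re}\varphi+i|\operatorname{Im}\varphi|)^{\delta},$$
with the root taken in $W$. For a disc $D$ of radius $\rho$, compactly contained in the domain of $\varphi$, put
$$\gamma_D(\varphi)=\rho^{-2}\inf\Big\{\int_D|T_\varphi-U|^2:\ U\text{ harmonic on }D\Big\}.$$
This quantity is continuous under uniform convergence of $\varphi$. It is unchanged when $D$ and the variable are translated or dilated together. For real $s\ne0$ it satisfies $\gamma_D(s\varphi)=|s|^{2\delta}\gamma_D(\varphi)$. Moreover,
$$\gamma_D(\varphi)>0\quad\text{if }\operatorname{Im}\varphi\text{ changes sign in }D. \tag{5}$$
Indeed, in that case $T_\varphi(D)\subset W$ meets both $\partial W$ and $\operatorname{int}W$. By the maximum principle $T_\varphi$ is not harmonic, and harmonic maps form a closed subspace of $L^2(D)$.

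Now let $\varphi$ be a nonconstant real rational function of $z=e^w$ whose zeros and poles lie on $\mathbb R\cup\{\infty\}$. We use the following standard fact.

> **(I)** If $\operatorname{Im}\varphi$ does not change sign in $S$, then the zeros and poles of $\varphi$ are simple and alternate around the circle $\mathbb R\cup\{\infty\}$.

Call $\varphi$ *compatible* with $c$ if $\varphi\ge0$ on arcs of label $0$, $\varphi\le0$ on arcs of label $1$, and all its poles are simple and lie at ends.

**Lemma 8.** Let $\varphi$ be compatible with $c$, and put $\lambda_e=\lim_{t\to0}|t||\varphi|^\delta$. Then $Q(\lambda)\ge\gamma_D(\varphi)$ for every disc $D\Subset S$.

*Proof.* The map $T=T_\varphi$ sends arcs of label $\ell$ into $L_\ell$, and has finite energy near the zeros of $\varphi$. Near a pole it equals $\lambda_e/\bar t$ times a real power series in $\bar t^{\,k}$ with constant term $1$. So $T$ is admissible with weights $\lambda$.

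Folding preserves energy density. Hence, almost everywhere,
$$|\nabla T|^2=|\nabla\varphi^\delta|^2=\tfrac12\Delta|\varphi|^{2\delta}.$$
Integrate this over $S_\varepsilon$. The normal derivative of $|\varphi|$ vanishes on the arcs away from zeros, and small semicircles about the zeros contribute $o(1)$. By orthogonality of the angular modes, each pole contributes
$$-\tfrac12\int_0^\alpha\varepsilon\,\partial_\rho|T|^2d\psi=\alpha\lambda_e^2\varepsilon^{-2}+o(1)=\int_0^\alpha|T|^2d\psi+o(1).$$
So $\mathcal E(T)=0$. Lemma 1 and Poincaré's inequality on $D$ now give
$$Q(\lambda)=\int_S|\nabla(T-F_\lambda)|^2\ge\gamma_D(\varphi).\qquad∎$$

Let $A_1,\dots,A_n$ be real numbers, with $n=q\pm2$, such that the values occurring an odd number of times are exactly $a_1,\dots,a_p$. Put
$$\varphi(w)=\frac{\prod_{i=1}^n2\sinh\frac{w-A_i}2}{\prod_{j=1}^q2\cosh\frac{w-b_j}2}=C\,z^{(q-n)/2}\,\frac{\prod_i(z-e^{A_i})}{\prod_j(z+e^{b_j})},\qquad C>0. \tag{6}$$
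This function is positive far to the right on the lower edge, and changes sign exactly at the marked points. So it is compatible with $c$. If $n=q-2$, its weights at $\pm\infty$ are $0$. If $n=q+2$ and $\sum A_i=\sum b_j$, they are both $1$.

**Lemma 9.** If $p<q$, then $\mu(c)=\infty$.

*Proof.* Here $q\ge2$. Add pairs of equal numbers to the $a_i$ to get a list of length $q-2$. The function (6) has two adjacent poles. By (I), (5) and Lemma 8, $Q^0$ takes a positive value. Now apply Lemma 3. ∎

Call $c$ *symmetric* if both sets $\{a_i\}$ and $\{b_j\}$ are invariant under $h\mapsto-h$. We will minimize $\mu$ over two classes. In each we define a function $\varphi_c$ by (6), with $n=q+2$.

- **Class $\mathcal A$** consists of all configurations with $p=q$, for fixed $k\ge2$ and $q\ge1$. The list $(A_i)$ is $a_0,a_0,a_1,\dots,a_q$, where $2a_0=\sum_{j=1}^q(b_j-a_j)$.
- **Class $\mathcal B$** consists of the symmetric configurations with $p=q+2$, for $k=2$ and fixed $q\ge2$. The list $(A_i)$ is $a_1,\dots,a_p$.

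In both cases $\sum A_i=\sum b_j$. So Lemma 8 gives
$$\mu(c)\ge\gamma_D(\varphi_c)\quad\text{for all discs }D\Subset S. \tag{7}$$
The function $\varphi_c$ has at least three zeros on the positive $z$-axis, counted with multiplicity, and no poles there. By (I) and (5),
$$\mu>0\quad\text{on }\mathcal A\text{ and on }\mathcal B. \tag{8}$$

## 6. Compactness

**Proposition 10.** Along a sequence in $\mathcal A$ or $\mathcal B$ on which $\mu$ is bounded above, all entries stay bounded and the $b_j$ stay uniformly apart.

*Proof.* We pass to subsequences freely and suppress the sequence index.

**Clusters.** Split the "zeros" $A_i$ and the "poles" $b_j$ into nonempty clusters with centres $h_1<\dots<h_M$. We can arrange that each number minus its centre converges, that $h_{l+1}-h_l\to\infty$, and that each $h_l$ has a limit in $[-\infty,\infty]$. Put
$$R_l=|\varphi_c(h_l+i\pi/2)|,\qquad s_l=-1+\#\{\text{zeros in clusters}\le l\}-\#\{\text{poles in clusters}\le l\}.$$
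On the line $v=\pi/2$,
$$\log|\varphi_c|=\tfrac12\sum|h-A_i|-\tfrac12\sum|h-b_j|+O(1).$$
Since $\sum A_i=\sum b_j$, it follows that
$$\log R_1=-h_1+O(1),\qquad \log R_{l+1}=\log R_l+s_l(h_{l+1}-h_l)+O(1). \tag{9}$$

The functions $\varphi_c(h_l+w)/R_l$ converge locally uniformly in $S$ to a real rational function $\varphi_l$ of $z$. Its positive zeros and negative poles correspond to the members of cluster $l$. It behaves like $z^{s_{l-1}}$ at $0$ and like $z^{s_l}$ at $\infty$, and it has no other zeros or poles.

Call cluster $l$ *large* if $R_l\to\infty$. For a large cluster, (7) forces $\gamma_D(\varphi_l)=0$ for every $D$. By (5) and (I):

> A large cluster contains at most one zero and at most one pole, counted with multiplicity, and $|s_l|\le1$. If moreover $s_{l-1}=-1$, it contains no pole.

Suppose $h_1\to-\infty$. By (9), cluster $1$ is large. Since $s_0=-1$, it consists of a single zero. Therefore
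$$s_1=0,\qquad\log R_2=-h_1+O(1). \tag{10}$$
We derive a contradiction in each class.

**Class $\mathcal A$.** By (10), $\log R_2+h_2\to\infty$. By (9), the property $\log R_l+h_l\to\infty$ passes from $l$ to $l+1$ whenever $s_l\ge-1$. In particular it does so whenever cluster $l$ is large. By induction, every cluster whose centre does not tend to $+\infty$ is large.

The cluster containing the double zero $a_0$ is not large. So $a_0\to+\infty$, and hence $h_M\to+\infty$. The same argument with $h$ reversed then gives $a_0\to-\infty$, a contradiction.

**Class $\mathcal B$.** By symmetry the last cluster is also a single zero, so $M\ge3$. By (10), cluster $2$ is large. If $h_2$ did not tend to $-\infty$, symmetry would force $M=3$. Cluster $2$ would then contain all $q\ge2$ poles, which is impossible. So $h_2\to-\infty$.

Take $h_1=a_1$, and put $h_*=(h_1+h_2)/2$ and $\varepsilon=e^{-(h_2-h_1)/2}\to0$. From (6),
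$$\varphi_c(h_*+w)=\pm e^{-h_1}(1-\varepsilon e^{-w})\frac{\prod_{i\ge2}(1-e^{w+h_*-a_i})}{\prod_j(1+e^{w+h_*-b_j})}=\pm e^{-h_1}\big(1+\varepsilon\xi(w)+o(\varepsilon)\big)$$
locally uniformly. Here $\xi=-e^{-w}-Be^w$ for a constant $B>0$.

Choose a disc $D\Subset S$ on which $\operatorname{Im}\xi=(e^{-h}-Be^h)\sin v$ changes sign. The folded map of $1+\varepsilon\xi+o(\varepsilon)$ is
$$1+\delta\varepsilon\,(\operatorname{Re}\xi+i|\operatorname{Im}\xi|)+o(\varepsilon),$$
and $|\operatorname{Im}\xi|$ is not harmonic on $D$. Since $2\delta=1$, (7) gives a constant $C_0>0$ such that eventually
$$\mu(c)\ge C_0\,e^{-h_1}\varepsilon^2=C_0\,e^{-h_2}\to\infty .$$
This is a contradiction.

So $h_1$ is bounded below in both classes. Reversing $h$ shows that $h_M$ is bounded above.

**Separation.** We may now assume that $\varphi_c$ converges to a function $\varphi$ of the form (6). By (7), $\gamma_D(\varphi)$ is bounded independently of $D$.

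Suppose $j\ge2$ of the poles collide at $w_0$. Then $\rho^j\varphi(w_0+\rho w)\to Cw^{-j}$ as $\rho\to0$, with $C$ real and nonzero. Choose a disc $D$ compactly contained in the lower half-plane, on which $\operatorname{Im}w^{-j}$ changes sign. By (5), $\gamma_{w_0+\rho D}(\varphi)$ grows like $\rho^{-2j\delta}$. This is a contradiction. ∎

## 7. Proof of part (a)

**Lemma 11.** For every $q\ge1$ there is a symmetric configuration with $p=q$ and $\mu<\infty$.

*Proof.* First consider the model configuration $c_0=(0;0)$. Let $F^0$ have weight $1$ at the middle end and weight $0$ at $\pm\infty$. Orient $\Sigma$ so that $t$ is holomorphic at the middle end. By Stokes' theorem and (2), with boundary integrals taken over $|t|=\varepsilon$ at that end,
$$2\int_{S_\varepsilon}\big(|\bar\partial F^0|^2-|\partial F^0|^2\big)=\int_0^\alpha\operatorname{Im}\big(\overline{F^0}\,F^0_\psi\big)d\psi+o(1)=\int_0^\alpha|F^0|^2d\psi+o(1).$$
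Since $|\nabla F^0|^2=2|\partial F^0|^2+2|\bar\partial F^0|^2$, we get
$$E_0:=\mathcal E(F^0)=4\int_S|\partial F^0|^2 .$$
If $E_0=0$, then $\overline{F^0}$ is a meromorphic function with a single simple pole on a surface of genus $k-1\ge1$. This is impossible, so $E_0>0$.

Let $U=sF^0+G$ be admissible for $c_0$. By Lemma 1,
$$\mathcal E(U)=E_0s^2+\int|\nabla G|^2,$$
and so $\int_{|h|>1}|\nabla U|^2\le C\mathcal E(U)$. For $h\ne0$, the two endpoints of the curve $v\mapsto U(h+iv)$ lie one on $L_0$ and one on $L_1$. These lines are transverse, so $\int|U|^2dv\le C\int|U_v|^2dv$. Therefore
$$\int_{|h|>1}|U|^2\,dh\,dv\le C\,\mathcal E(U). \tag{11}$$

Now take $a_j=b_j=\big(j-\frac{q+1}2\big)L$ with $L$ large. We use the standard IMS localization. Choose functions $\chi_j(h)$ with $\sum\chi_j^2=1$ and $|\chi_j'|\le C/L$, such that $\chi_j=1$ for $|h-b_j|\le1$ and $\chi_j$ is supported in $(b_{j-1},b_{j+1})$. Here $b_0=-\infty$ and $b_{q+1}=+\infty$.

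Let $F=F_\lambda$ with $\lambda_{\pm\infty}=0$. After translating $w$, and composing with $\sigma$ if necessary, each $\chi_jF$ is admissible for $c_0$. Its middle weight is $\lambda_j$, and its other weights are zero. We have
$$\sum_j|\nabla(\chi_jF)|^2=|\nabla F|^2+|F|^2\sum_j(\chi_j')^2 .$$
Together with (11), this gives, for $L$ large,
$$-Q^0(\lambda)=\mathcal E(F)\ge(1-CL^{-2})\sum_j\mathcal E(\chi_jF)\ge\tfrac12E_0\sum_j\lambda_j^2 .$$
So $\mu<\infty$ by Lemma 3. ∎

To prove (a), put $q=r-2$ and take a minimizing sequence for $\mu$ in $\mathcal A$. The infimum is finite by Lemma 11 and (8). By Proposition 10 and Lemma 5, a subsequence has a limit configuration $c'$ with $p'\le q$ axis points and $\mu(c')\le\inf_{\mathcal A}\mu$. Lemma 9 forces $p'=q$.

Thus $c'$ minimizes $\mu$ on the open set $\mathcal A\subset\mathbb R^{2q}$. It is a critical point, and its value is positive by (8). Propositions 6 and 7 give a properly embedded minimal surface with $q+2=r$ ends. By (1) its genus is $(k-1)(r-2)$. ∎

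## 8. Proof of part (b)

Let $k=2$ and $q=r-2\ge2$.

The reflection $w\mapsto-\bar w$ carries a configuration to its mirror image. It preserves labels if $q$ is even and exchanges them if $q$ is odd. An exchange of labels is undone by applying $\sigma$ to the target. So $\mu$ is invariant under this reflection.

For a symmetric configuration with $\mu<\infty$, uniqueness shows that the maximizing weights are symmetric. The corresponding map satisfies
$$F(-\bar w)=F(w)\quad(q\text{ even}),\qquad F(-\bar w)=\sigma F(w)\quad(q\text{ odd}). \tag{12}$$

The next lemma says that adding a small handle lowers $\mu$.

**Lemma 12.** Let $c$ be symmetric, with $p=q$ and $\mu(c)<\infty$. Let $c_\varepsilon\in\mathcal B$ be obtained by adding the axis points $\pm\varepsilon$. Then $\mu(c_\varepsilon)<\mu(c)$ for small $\varepsilon>0$.

*Proof.* The labels of $c_\varepsilon$ differ from those of $c$ only on the interval $(-\varepsilon,\varepsilon)$, where they are exchanged. By Lemmas 5 and 3, $\mu(c_\varepsilon)<\infty$ for small $\varepsilon$, and the maximizing weights $\lambda^\varepsilon$ converge to those of $c$. Let $F_\varepsilon$ and $F$ be the corresponding harmonic maps.

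Fix a small half-disc $V$ about $w=0$. Then $F_\varepsilon\to F$ in $C^1$ on its closed semicircle. The segment $h=0$ divides $V$ into two quarter-discs. Each borders one arc of $c$, of label $\ell$ say. Call the side of the bisector containing the ray $e^{i\ell\alpha}\mathbb R_+$ the *correct side* for that quarter-disc.

We claim that, for small $\varepsilon$, $F_\varepsilon$ maps each quarter-circle into its closed correct side.

- If $q$ is even, $0$ lies on an arc of $c$. By Lemma 2, $F(0)$ lies strictly on the correct side, and the claim follows.
- If $q$ is odd, $0$ is an axis point of $c$. By (12), $d_e=0$ there, so $F=m_et+O(|t|^3)$ with $m_e>0$. The image of the semicircle under $F$ therefore crosses the bisector only at $h=0$, and does so transversally. By (12), $F_\varepsilon$ also maps the segment $h=0$ into the bisector. The claim follows from $C^1$ convergence.

Define $U$ by replacing $F_\varepsilon$ with $\sigma F_\varepsilon$ at those points of each quarter-disc where $F_\varepsilon$ lies on the wrong side. By the claim, $U$ is continuous across the semicircle. It is also continuous across $h=0$: for even $q$ the two quarter-discs have the same correct side, and for odd $q$ that segment maps into the bisector.

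On $(-\varepsilon,\varepsilon)$, the replacement moves the boundary values to the lines prescribed by $c$. The other boundary values are unchanged. Thus $U$ is admissible for $c$ with weights $\lambda^\varepsilon$, and
$$\mathcal E(U)=\mathcal E(F_\varepsilon)=-\mu(c_\varepsilon).$$

The map $U$ agrees with $F_\varepsilon$ outside $V$, but not everywhere. By unique continuation it is not harmonic. Lemma 1 therefore gives
$$-\mu(c_\varepsilon)=\mathcal E(U)>-Q_c(\lambda^\varepsilon)\ge-\mu(c).\qquad∎$$

By Lemmas 11 and 12 and by (8), $\inf_{\mathcal B}\mu$ is finite. By Proposition 10 and Lemma 5, a minimizing sequence subconverges to a symmetric configuration $c'$ with $p'\le q+2$ and $\mu(c')\le\inf_{\mathcal B}\mu$. Lemma 9 excludes $p'<q$, and Lemma 12 excludes $p'=q$. So $c'\in\mathcal B$ is a minimizer.

Mirror reflection acts on configurations as a linear isometry of $\mathbb R^{2q+2}$ that preserves $\mu$. The gradient of $\mu$ at $c'$ therefore lies in the subspace of symmetric configurations. Since $c'$ minimizes $\mu$ there, the gradient vanishes.

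By (8), Propositions 6 and 7 apply. They give a properly embedded minimal surface with $q+2=r$ ends. By (1) its genus is $q+1=r-1$. ∎
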